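\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\ddc}{dd^c}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\wZ}{\widetilde{Z}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Grass}{\operatorname{Grass}}

\begin{document}

\title[$L^2$-periods and holomorphic retractions]
{$L^2$-periods, Monge--Amp\`ere equations and holomorphic retractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

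\begin{abstract}
We prove that a continuous map from a projective manifold to a K\"ahler
hyperbolic manifold, holomorphic and surjective on a subvariety, can be
replaced by a holomorphic map with the same restriction. We prove a similar
theorem for finite maps defined on one fibre of an algebraic family. It
follows that a K\"ahler hyperbolic submanifold which is a topological retract
is a holomorphic retract, and that an algebraic family of K\"ahler hyperbolic
manifolds with finite monodromy up to homotopy is isotrivial.
\end{abstract}

\subjclass{14D07, 32G05, 32Q15, 32W20}
\keywords{Period map, $L^2$-cohomology, theorem of the fixed part, K\"ahler
hyperbolic manifolds, Monge--Amp\`ere equation, rigidity}

\maketitle

\tableofcontents

\section*{Introduction}

Two properties make periods useful in moduli problems. They are \emph{rigid}:
by the theorem of the fixed part \cite{Griffiths,Deligne,Schmid}, a
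cohomology class which is invariant in an algebraic family has constant Hodge
components. In favourable cases they are also \emph{faithful}: a constant
piece of Hodge structure comes from a map to a constant variety. For curves
and abelian varieties both properties hold, and so an algebraic family with
finite monodromy is isotrivial. For varieties of general type of higher
dimension this conclusion is false (Example~\ref{ex.sharp}). Here we recover
it, in every dimension, for Gromov's K\"ahler hyperbolic manifolds, by using
the periods of square integrable forms on the universal covering.

A compact K\"ahler manifold $Z$ is \emph{K\"ahler hyperbolic} if one of its
K\"ahler forms becomes the differential of a bounded $1$-form on the universal
covering $\wZ$. Examples are the compact quotients of bounded symmetric
domains, the aspherical compact K\"ahler manifolds with word hyperbolic
fundamental group, and the compact submanifolds of moduli spaces of curves
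with level structure \cite{Gromov91,McMullen}. The class is closed under
taking products, submanifolds and smooth finite ramified coverings.

The classical way to produce holomorphic maps from topological data is to
deform a continuous map to a harmonic one. This gives Siu's rigidity theorem
\cite{Siu}, a global form of the theorem of Calabi and Vesentini \cite{CV},
and Zheng's theorem for nonpositively curved surfaces \cite{Zheng}. There is
also a theorem of the fixed part for linear representations of the fundamental
group \cite{KP}. These methods need either a strong sign condition on the
curvature tensor or a linear representation, and K\"ahler hyperbolicity
provides neither. Already negative sectional curvature, the hypothesis of
Yau's rigidity conjecture (see \cite{ChenYang}), is too weak for Siu's
argument in dimension greater than two.

For a K\"ahler hyperbolic manifold $Z$ we prove the following.
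\begin{enumerate}
\item Let $X$ be a subvariety of a projective manifold $M$. A surjective
morphism $X\to Z$ which extends continuously to $M$ extends holomorphically to
$M$ (Theorem~\ref{thm.subvariety}). In particular, if $Z\subseteq M$ is a
topological retract, then it is a holomorphic retract.

\item Let $\sX\to B$ be a smooth projective family over a quasi-projective
manifold. A finite surjective morphism from one fibre to $Z$ which extends
continuously to $\sX$ extends holomorphically to $\sX$
(Theorem~\ref{thm.family}).

\item If $Z$ is a fibre of such a family and the monodromy is finite in the
group of homotopy classes of self-equivalences of $Z$, then every fibre is
isomorphic to $Z$ (Theorem~\ref{thm.isotrivial}). In particular, if $Z$ is
aspherical and $\Out(\pi_1(Z))$ is finite, then $Z$ is rigid and is defined
over a number field.
\end{enumerate}

Rigid means that all small deformations are isomorphic to $Z$. We do not prove
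that $H^1(Z,T_Z)=0$, and we do not compare complex structures which are not
deformation equivalent.

There are three parts. The first shows that an invariant $L^2$-class of type
$(n,0)$, where $n=\dim Z$, gives a closed holomorphic $n$-form on a covering
of the total space. As in the description of the period map by Fiorenza and
Manetti \cite{FM}, everything there rests on Cartan's homotopy formula. The
second part contains the main point: any two such forms are proportional at
every point. The third part turns this proportionality into a holomorphic map.

\medskip
\textbf{General notation.}
Manifolds are connected and varieties are irreducible. A covering of a
manifold may have finitely many connected components, and a $G$-covering is a
principal bundle for the discrete group $G$. A form or a bundle and its
pull-back to a covering have the same name. We put $\ddc=i\de\debar$. For a
real $(1,1)$-form $T=i\sum T_{j\bar k}\,dz_j\wedge d\bar z_k$, a tangent
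vector $\xi$ of type $(1,0)$ and an $(n,0)$-form $s$ we write
\[ T(\xi)=\sum T_{j\bar k}\,\xi_j\bar\xi_k,\qquad
\Theta_s=i^{n^2}s\wedge\bar s.\]
We assume $n\ge1$. The letter $C$ denotes positive constants, which may change
from line to line.

\bigskip
\part{$L^2$-periods}

The results of this part are Hilbert space versions of classical facts of
Griffiths and Schmid \cite{Griffiths,Schmid}. We give proofs because traces
and determinants are not available in infinite rank. For the general theory of
Hodge structures on $L^2$-cohomology see \cite{Gromov91,Eyssidieux}.

\section{Conventions on coverings}\label{sec.conventions}

Let $Y\to M$ be a covering of a compact Riemannian manifold. We call a smooth
form on $Y$ \emph{tame}, \emph{summable} or \emph{square summable} if the form
and each of its covariant derivatives belong to $L^\infty$, $L^1$ or $L^2$
respectively. By the Sobolev inequalities on balls of a fixed radius, the
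$C^k$-norms of a summable form on the lifts of a small ball of $M$ have finite
sum. In particular summable forms are tame. By elliptic estimates, holomorphic
and harmonic forms in $L^2$ are square summable. Since $Y$ is complete,
$\int_Yd\eta=0$ whenever $\eta$ and $d\eta$ are integrable.

If $Y$ covers the total space of a proper submersion $\sX\to B$, we say that a
form is \emph{relatively} (square) summable if the above condition holds over
every compact subset of $B$.

Let $H^k_{(2)}(Y)$ be the space of closed square summable $k$-forms modulo the
closure of the differentials of square summable forms. It is isomorphic to the
Hilbert space of $L^2$ harmonic $k$-forms. It is functorial for pull-backs of
coverings, and homotopic maps induce the same homomorphism; thus pull-back is
defined for continuous maps. If $M$ is K\"ahler, the Hodge decomposition
$H^k_{(2)}=\bigoplus H^{p,q}_{(2)}$ and the Hodge--Riemann relations hold
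\cite[\S1]{Gromov91}. Holomorphic maps preserve this decomposition, and
$H^{p,0}_{(2)}(Y)$ is the space of $L^2$ holomorphic $p$-forms, all of which
are closed.

\begin{definition}
A covering $Y\to X$ of a compact K\"ahler manifold is \emph{hyperbolic} if
there are a K\"ahler form $\theta$ on $X$ and a smooth real $1$-form $\alpha$
on $Y$ with $\theta=d\alpha$ and $\sup|\alpha|<\infty$. The manifold $X$ is
\emph{K\"ahler hyperbolic} if its universal covering is hyperbolic.
\end{definition}

\begin{theorem}[Gromov {\cite[1.4.A, 0.4.A]{Gromov91}}]\label{thm.gromov}
If $Y\to X$ is hyperbolic and $\dim X=n$, then
\begin{equation}\label{eq.gap}
\text{$d$ has closed range on $L^2$-forms, and $H^k_{(2)}(Y)=0$ for $k\ne n$.}
\end{equation}
Moreover, every K\"ahler hyperbolic manifold is projective.
\end{theorem}

Property \eqref{eq.gap} depends only on the differentiable covering. If it
holds for one fibre of a family, it therefore holds for all fibres. This is
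all we need; for the behaviour of hyperbolicity itself under deformation see
\cite{FuWu}. Notice also that a hyperbolic covering has no compact analytic
subset of positive dimension, because its K\"ahler form is exact. In
particular a K\"ahler hyperbolic manifold contains no rational curves.

\section{The $L^2$ period map and its fixed part}\label{sec.period}

In this section and the next, $f\colon\sX\to B$ is a proper holomorphic
submersion from a K\"ahler manifold to a Riemann surface, with connected
fibres $X_t$ of dimension $n$. We fix a covering $Y\to\sX$ and assume that the
induced coverings $Y_t\to X_t$ satisfy \eqref{eq.gap}.

The spaces $H^n_{(2)}(Y_t)$ form a local system on $B$, with flat connection
$\nabla$. Trivialize $f$ differentiably over a disc with coordinate $t$. The
Laplacians of the $Y_t$ become a smooth family of elliptic operators between
fixed Sobolev spaces. By \eqref{eq.gap} their nonzero spectrum stays away from
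$0$, locally uniformly in $t$. Integrating the resolvent on a small circle
around $0$, we see that harmonic projections and Green operators depend
smoothly on $t$. So the spaces $E^p_t=H^{p,n-p}_{(2)}(Y_t)$ form smooth Hilbert
bundles.

Lift $\de/\de t$ to a smooth vector field $\xi$ of type $(1,0)$ on $\sX$.
Extend a smooth section of $E^p$ to a form $a$ of type $(p,n-p)$ on $Y$. By
Cartan's formula, $\nabla_ta$ and $\nabla_{\bar t}a$ are represented by the
restrictions to the fibres of the contractions $i_\xi da$ and
$i_{\bar\xi}da$. Looking at types we get
\[ \nabla_t=D_t+A,\qquad \nabla_{\bar t}=D_{\bar t}+A',\]
where $D$ preserves each $E^p$, $A(E^p)\subseteq E^{p-1}$ and
$A'(E^p)\subseteq E^{p+1}$. The operator $A$ is the differential of the period
map. All classes are primitive by \eqref{eq.gap}. Thus, up to a constant
factor, the flat pairing $\int a\wedge\bar b$ makes the $E^p$ orthogonal and
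equals $(-1)^p$ times the $L^2$ product on $E^p$. It follows that $D$ is
unitary and $A'=A^*$. The flatness of $\nabla$ gives
\begin{equation}\label{eq.flat}
[D_{\bar t},A]=0,\qquad [D_t,D_{\bar t}]=A^*A-AA^*.
\end{equation}

\begin{lemma}\label{lem.schwarz}
If $B$ is the unit disc, then $\|A\|\le (n+1)/(1-|t|^2)$ in operator norm.
\end{lemma}

\begin{proof}
Let $a_p$ be the norm of $A\colon E^p\to E^{p-1}$, so that $a_0=a_{n+1}=0$.
Put $k_p=p(n+1-p)$ and consider the continuous function
$N=\max_{1\le p\le n}a_p^2/k_p$. Fix $t_0$ with $N(t_0)>0$ and an index $p$
attaining the maximum at $t_0$.

By prescribing their Taylor coefficients of order at most two, we can find
smooth families of operators $P\colon E^p_{t_0}\to E^p_t$ and
$Q\colon E^{p-1}_{t_0}\to E^{p-1}_t$, equal to the identity at $t_0$, with
\[ D_tP,\ D_{\bar t}Q=O(|t-t_0|),\qquad D_{\bar t}P,\ D_tQ=O(|t-t_0|^2).\]
For unit vectors $x\in E^p_{t_0}$ and $y\in E^{p-1}_{t_0}$ with
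$\langle Ax,y\rangle\neq0$, the function
\[ u_{x,y}=\log\frac{|\langle APx,Qy\rangle|^2}{k_p\,\|Px\|^2\,\|Qy\|^2}\]
is at most $\log N$. By \eqref{eq.flat} we have
$\de_{\bar t}\langle APx,Qy\rangle=O(|t-t_0|^2)$, and at the point $t_0$
\begin{align*}
\de_t\de_{\bar t}u_{x,y}&=\|Ax\|^2-\|A^*x\|^2+\|A^*y\|^2-\|Ay\|^2\\
&\ge 2|\langle Ax,y\rangle|^2-a_{p+1}^2-a_{p-1}^2 .
\end{align*}
Let $|\langle Ax,y\rangle|$ tend to $a_p(t_0)$. The functions $u_{x,y}$ stay
bounded in $C^3$ on a fixed neighbourhood of $t_0$, so a subsequence converges
in $C^2$. Its limit $u$ satisfies $u\le\log N$, with equality at $t_0$, and
\[ \de_t\de_{\bar t}u(t_0)\ge(2k_p-k_{p+1}-k_{p-1})N(t_0)=2N(t_0).\]

Now we use Ahlfors' argument. For $r<1$ the function
$\rho=r^2/(r^2-|t|^2)^2$ satisfies $\de_t\de_{\bar t}\log\rho=2\rho$. If
$N/\rho$ has a positive maximum on $\{|t|<r\}$ at $t_0$, then $u-\log\rho$ has
a local maximum there, and so $N(t_0)\le\rho(t_0)$. Hence $N\le\rho$, and we
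let $r\to1$.
\end{proof}

\begin{theorem}[Fixed part]\label{thm.fixed}
Assume that $B$ is an algebraic curve. Then the Hodge components of a global
flat section $e$ of $H^n_{(2)}(Y_t)$ are flat. In particular, if $e$ has type
$(n,0)$ at one point, then it has type $(n,0)$ everywhere.
\end{theorem}

\begin{proof}
We may assume $e\ne0$. From $D_te=-Ae$, $D_{\bar t}e=-A^*e$ and
\eqref{eq.flat} we get
\[ \de_t\|e\|^2=-2\langle Ae,e\rangle,\qquad
\de_t\de_{\bar t}\|e\|^2=2\|Ae\|^2+2\|A^*e\|^2.\]
By the Cauchy--Schwarz inequality $\log\|e\|^2$ is subharmonic, and
$|\de_t\log\|e\|^2|\le2\|A\|$. Let $t$ be a coordinate centred at a point at
infinity of $B$. Lemma~\ref{lem.schwarz}, applied to the universal covering of
a punctured disc, gives $\|A\|\le C/(|t|\log(1/|t|))$ for small $t$. Therefore
$\log\|e\|^2\le C\log\log(1/|t|)$. So $\log\|e\|^2$ extends to a subharmonic
function on the compactification of $B$, and is constant. Thus $Ae=A^*e=0$ and
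$De=0$. These equations hold separately for each Hodge component.
\end{proof}

\section{From flat classes to holomorphic forms}

\begin{proposition}\label{prop.closed}
Let $e$ be a flat section of $H^n_{(2)}(Y_t)$ which has type $(n,0)$
everywhere. There is a unique relatively square summable holomorphic $n$-form
$s$ on $Y$ whose restriction to each $Y_t$ is $e_t$. It is closed, and it
depends linearly and continuously on $e$.
\end{proposition}

\begin{proof}
The difference of two such forms is $dt\wedge u$, where
$u|_{Y_t}\in H^{n-1,0}_{(2)}(Y_t)=0$. This proves uniqueness, so we may work
over a disc. Extend the forms $e_t$ to a relatively square summable smooth
$(n,0)$-form $s'$ on $Y$. Then
\[ ds'=dt\wedge a+d\bar t\wedge b,\]
where $b$ has type $(n,0)$ and $a$ has components of types $(n,0)$ and
$(n-1,1)$. The restrictions $a_t$ and $b_t$ are closed, and their classes
$\nabla_te$ and $\nabla_{\bar t}e$ vanish. A closed $L^2$-form of type $(p,0)$
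is harmonic, so $b_t=0$.

The $(n-1,1)$-component $\eta_t$ of $a_t$ is $\debar$-closed and has zero
harmonic projection. Hence $\eta_t=\debar u_t$, where
$u_t=\debar^*\mathcal{G}_t\eta_t$ and $\mathcal{G}_t$ is the Green operator.
The form $a_t-du_t$ is closed, has type $(n,0)$ and has zero class, so it
vanishes.

Extend the smooth family $u_t$ to a relatively square summable $(n-1,0)$-form
$u$ on $Y$, and put $s=s'+dt\wedge u$. Since $a-du$ and $b$ vanish on the
fibres, $ds=dt\wedge d\bar t\wedge w$ with $w$ of type $(n-1,0)$. The identity
$d^2s=0$ says that $w|_{Y_t}$ is closed. It is therefore an element of
$H^{n-1,0}_{(2)}(Y_t)=0$. Thus $s$ is closed and of type $(n,0)$, hence
holomorphic. Every step is linear and continuous in $e$.
\end{proof}

\bigskip
\part{Monge--Amp\`ere equations on coverings}

A holomorphic $n$-form on a manifold of dimension $n+1$ has a kernel, which is
a line field away from the zeros of the form. We prove in two situations that
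all closed $L^2$ holomorphic $n$-forms have the same kernel. For $n=1$ this is
the kind of statement which underlies Gromov's $L^2$ version of the
Castelnuovo--de Franchis theorem \cite{Gromov89,ABR}. Its proof uses the wedge
product of two forms, which vanishes for degree reasons when $n>1$.

We use instead a K\"ahler form $\delta\omega-\ddc v$, with $\delta$ small,
whose volume is concentrated in a prescribed region. Two different kernels
force this form to be too degenerate to carry that volume. Concentration of
mass by Monge--Amp\`ere equations is due to Demailly \cite{Demailly93}, and
the comparison between the determinant of a solution and its pairings with
positive forms appears, for compact manifolds, in \cite{Popovici}.

\section{Summable solutions}

Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $m$ and $Y\to M$
a covering. A form on $Y$ is \emph{uniformly positive} if it dominates a
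positive constant multiple of the corresponding power of $\omega$.

\begin{lemma}\label{lem.linear}
Let $S$ be a closed $(m-1,m-1)$-form and $\Omega$ a volume form on $Y$, both
tame and uniformly positive. Let $u$ be a bounded smooth real function with
\[ u\,\Omega-\ddc u\wedge S=w\,\Omega .\]
If $w\ge0$ then $u\ge0$. If $w$ is summable then $u$ is summable, with bounds
depending only on the bounds for $S$, $\Omega$ and $w$.
\end{lemma}

\begin{proof}
The first statement follows from the Omori--Yau maximum principle, and it
implies that bounded solutions are unique. For the second, solve the equation
with zero boundary values on an exhaustion of $Y$ by smooth relatively compact
domains. By the maximum principle the solution operators have norm at most $1$
on $L^\infty$. Since $S$ is closed they are symmetric with respect to
$\Omega$, so they also have norm at most $1$ on $L^1(\Omega)$. A subsequence
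of the solutions converges locally to a bounded solution, which must be $u$.
Hence $\|u\|_{L^1}\le\|w\|_{L^1}$. Finally we sum the interior estimates
\[ \|u\|_{C^k(U)}\le C\big(\|u\|_{L^1(U')}+\|w\|_{C^k(U')}\big)\]
over the lifts $U\Subset U'$ of finitely many pairs of balls in $M$.
\end{proof}

\begin{proposition}\label{prop.ma}
Let $\mu\ge0$ be a summable $(m,m)$-form on $Y$. There is a unique tame
function $v$ such that $T=\omega-\ddc v$ is uniformly positive and
\begin{equation}\label{eq.ma}
T^m=e^{-v}(\omega^m+\mu).
\end{equation}
It is nonnegative and summable, and
\begin{gather}
\int_Y(1-e^{-v})(\omega^m+\mu)=\int_Y\mu,\label{eq.mass}\\
0\le\int_Yv\,T^k\wedge\omega^{m-k}\le\int_Y\mu\qquad(0\le k\le m).
\label{eq.energy}
\end{gather}
If the data vary in a family over a Riemann surface and $\mu$ is relatively
summable, then $v$ is smooth on the total space and relatively summable.
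\end{proposition}

\begin{proof}
Cheng and Yau \cite[Theorem 4.4]{ChengYau} proved that, on a complete K\"ahler
manifold of bounded geometry and for $F$ tame, the equation
$(\omega+\ddc\psi)^m=e^{\psi+F}\omega^m$ has a unique tame solution with
$\omega+\ddc\psi$ uniformly positive. We take $F=\log(1+\mu/\omega^m)$ and
$v=-\psi$. Equation \eqref{eq.ma} can be written as
\[ v\,\Omega-\ddc v\wedge S=e^{-v}\mu,\qquad
\Omega=\frac{1-e^{-v}}{v}\,\omega^m,\quad
S=\sum_{k=0}^{m-1}T^k\wedge\omega^{m-1-k}.\]
By Lemma~\ref{lem.linear}, $v$ is nonnegative and summable. Integrating the
last equation gives \eqref{eq.mass}. For $R=T^k\wedge\omega^{m-1-k}$ we have
\[ \int_Yv\,(T-\omega)\wedge R=\int_Yi\de v\wedge\debar v\wedge R\ge0,\]
so the integrals in \eqref{eq.energy} increase with $k$. The upper bound for
$k=m$ follows from \eqref{eq.mass} and $ve^{-v}\le1-e^{-v}$.

For the last statement, trivialize the family differentiably over a disc and
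write \eqref{eq.ma} as
\begin{equation}\label{eq.ma2}
(T^m-\omega^m)+(1-e^{-v})\,\omega^m-e^{-v}\mu=0.
\end{equation}
The linearization in $v$ is $L(u)=u\,T^m-m\,\ddc u\wedge T^{m-1}$. By the
maximum principle and the Schauder estimates it is an isomorphism between the
uniform H\"older spaces $C^{k+2,\gamma}$ and $C^{k,\gamma}$. The implicit
function theorem shows that $v$ depends smoothly on the parameters, with tame
derivatives. Let $u$ be a derivative of $v$ of order $r$ in the parameters.
Differentiating \eqref{eq.ma2} expresses $L(u)$ as a sum of products of tame
factors. Each product has a factor which is $1-e^{-v}$, or a derivative of
$\mu$, or a derivative of $v$ of order less than $r$ in the parameters. By
induction on $r$ and Lemma~\ref{lem.linear}, $u$ is summable, locally
uniformly in the parameters.
\end{proof}

\section{Two inequalities}

The first inequality will prevent the solutions from tending to $+\infty$ when
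the K\"ahler form is rescaled. It combines Gromov's use of a bounded primitive
with an integration by parts familiar in pluripotential theory
(compare \cite{Blocki}).

\begin{lemma}\label{lem.poincare}
Let $W\to D$ be a covering of a compact K\"ahler manifold of dimension $n$.
Let $\kappa\ge0$ be a closed $(1,1)$-form on $D$, and let $\alpha$ be a real
$1$-form on $W$ with $|d\alpha|$ bounded and
\begin{equation}\label{eq.kappa}
\kappa\le c\,(d\alpha)^{1,1},\qquad
i\alpha^{1,0}\wedge\alpha^{0,1}\le c\,\kappa
\end{equation}
for some $c>0$. For every K\"ahler form $\omega$ on $D$ and every summable
$v\ge0$ on $W$ such that $T=\omega-\ddc v\ge0$, we have
\[ \int_Wv^{n+1}\kappa^n\le C\int_Wv\,T^n,\]
where $C$ depends only on $n$ and $c$.
\end{lemma}

\begin{proof}
Put $I_k=\int v^{n+1-k}\,T^k\wedge\kappa^{n-k}$. Fix $k<n$, and let
$p=n+1-k\ge2$ and $R=T^k\wedge\kappa^{n-1-k}$. The form $R$ is closed and
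positive. By Stokes' formula and the Cauchy--Schwarz inequality,
\begin{align*}
I_k&\le c\int v^p\,d\alpha\wedge R=-cp\int v^{p-1}dv\wedge\alpha\wedge R\\
&\le2cp\,\Big(\int v^{p-2}\,i\de v\wedge\debar v\wedge R\Big)^{1/2}
(c\,I_k)^{1/2}.
\end{align*}
On the other hand
\[ (p-1)\int v^{p-2}\,i\de v\wedge\debar v\wedge R
=\int v^{p-1}(T-\omega)\wedge R\le I_{k+1}.\]
Hence $I_k\le4c^3p^2I_{k+1}$, and so $I_0\le CI_n$.
\end{proof}

\begin{lemma}\label{lem.hadamard}
Let $(U',\omega)$ be a K\"ahler manifold of dimension $m$ and $U\Subset U'$ a
nonempty open set. Let $\xi_1,\dots,\xi_r$ be $(1,0)$ vector fields which are
linearly independent at every point of $U'$. For every $c>0$ there is a
constant $C$ with the following property. If $0<\delta\le1$, $\lambda>0$ and
$v$ is a smooth function on $U'$ such that
\[ \int_{U'}|v|\,\omega^m\le c,\qquad T=\delta\omega-\ddc v\ge0,\qquad
T^m\ge\lambda e^{-v}\omega^m\ \text{ on }U,\]
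then
\[ \lambda\le C\prod_{j=1}^r\int_Ue^{-v}\,T(\xi_j)\,\omega^m.\]
\end{lemma}

\begin{proof}
Hadamard's inequality for determinants gives, on $U$,
\[ \lambda\,e^{-(r+1)v}\le
C\,(\tr_\omega T)^{m-r}\prod_{j=1}^re^{-v}T(\xi_j).\]
Take $m$-th roots, integrate over $U$ and apply H\"older's inequality. The
integral of $e^{-(r+1)v/m}$ has a positive lower bound by Jensen's inequality.
The integral of $\tr_\omega T$ is bounded above because, for a fixed cut-off
function $\chi\ge0$ equal to $1$ on $U$,
\[ \int\chi\,T\wedge\omega^{m-1}
=\delta\int\chi\,\omega^m-\int v\,\ddc\chi\wedge\omega^{m-1}\le C.\qedhere\]
\end{proof}

We shall use this lemma together with a remark from linear algebra. In
dimension $n+1$, let $s=i_\xi(dz_0\wedge\dots\wedge dz_n)$, so that $\xi$
spans the kernel of $s$. Then $T\wedge\Theta_s$ equals $T(\xi)$ times a
constant positive volume form.

\section{Proportionality on a compact manifold}

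\begin{theorem}\label{thm.propcompact}
Let $M$ be a compact K\"ahler manifold of dimension $n+1$, $D\subset M$ a
smooth hypersurface, $Y\to M$ a covering and $W\subset Y$ the inverse image of
$D$. Assume that there are forms $\kappa$ and $\alpha$ as in
Lemma~\ref{lem.poincare}, with $\kappa^n$ not identically zero. Then any two
$L^2$ holomorphic $n$-forms on $Y$ are linearly dependent at every point.
\end{theorem}

\begin{proof}
We may assume that $Y$ is connected. Suppose that $s_1,s_2$ are linearly
independent on a coordinate ball $U'$, with kernels spanned by vector fields
$\xi_1,\xi_2$, and let $U\Subset U'$ be a smaller ball. Fix a K\"ahler form
$\omega$ on $M$ and a compactly supported top degree form $\rho\ge0$ on $Y$,
equal to $\omega^{n+1}$ on $U$. For $0<\delta\le1$ apply
Proposition~\ref{prop.ma} to $\omega_\delta=\delta\omega$ and $\mu=\delta\rho$.
We get
\[ T=\omega_\delta-\ddc v,\qquad
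T^{n+1}=e^{-v}(\omega_\delta^{n+1}+\delta\rho).\]
All constants below are independent of $\delta$.

We first bound $\int_WvT^n$. By the Poincar\'e--Lelong formula
$[D]=\beta+\ddc\varphi$, where $\beta\le C\omega$ is smooth and $\varphi\le0$
is integrable on $M$. The form $vT^n$ is summable, so by a partition of unity
it can be used as a test form on $Y$. This gives
\[ \int_Wv\,T^n=\int_Yv\,T^n\wedge\beta
+\int_Y(-\varphi)\,(T-\omega_\delta)\wedge T^n.\]
By \eqref{eq.energy} the first term is at most
\[ \frac{C}{\delta}\int_Yv\,T^n\wedge\omega_\delta\le C\int_Y\rho.\]
For the second term put $x=T^{n+1}/\omega_\delta^{n+1}$. The inequality
between arithmetic and geometric means gives
$\omega_\delta\wedge T^n\ge x^{n/(n+1)}\omega_\delta^{n+1}$. Since $v\ge0$, it
follows that
\[ (T-\omega_\delta)\wedge T^n\le\big(x-x^{n/(n+1)}\big)\,\omega_\delta^{n+1}
\le\max(x-1,0)\,\omega_\delta^{n+1}\le\delta\rho.\]
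So the second term is at most $\int_Y(-\varphi)\rho$, and $\int_WvT^n\le C$.

By Lemma~\ref{lem.poincare} we get $\int_Wv^{n+1}\kappa^n\le C$. In particular
the minimum of $v$ on a fixed compact set is bounded. The functions $-v$ are
nonpositive, they satisfy $\ddc(-v)\ge-\omega$, and $Y$ is connected. By the
compactness theorem for subharmonic functions they are bounded in
$L^1_{\rm loc}(Y)$. Shrinking $U'$ slightly, we have
$\int_{U'}v\,\omega^{n+1}\le C$.

Finally, the forms $\Theta_{s_j}$ are closed and integrable, and $v$ is tame.
Therefore
\[ \int_UT(\xi_j)\,\omega^{n+1}\le C\int_YT\wedge\Theta_{s_j}
=C\delta\int_Y\omega\wedge\Theta_{s_j}.\]
Lemma~\ref{lem.hadamard}, with $r=2$ and $\lambda=\delta$, now gives
$\delta\le C\delta^2$. This is false for small $\delta$.
\end{proof}

\section{Proportionality in a family}

Over an open base the previous argument is not available. The covering need
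not extend to a compactification, and we have no bound for the forms at
infinity. We therefore solve the Monge--Amp\`ere equation on each fibre and
consider the Aubin--Mabuchi energy of the solution (see \cite{BBGZ} for this
functional on compact manifolds). It turns out to be a bounded and almost
subharmonic function on the base. This removes any need to study degenerate
fibres.

\begin{theorem}\label{thm.propfamily}
Let $f\colon\sX\to B$ be a smooth projective morphism to a smooth algebraic
curve, with connected fibres of dimension $n$. Let $Y\to\sX$ be a covering
such that $Y_0\to X_0$ is hyperbolic for some point $0\in B$. Then any two
closed, relatively square summable, holomorphic $n$-forms on $Y$ are linearly
dependent at every point.
\end{theorem}

Fix two such forms $s_1,s_2$ and a K\"ahler form $\omega$ on $\sX$. Let $f_*$
denote integration along the fibres of $Y\to B$. It commutes with $\de$ and
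$\debar$ on relatively summable forms. The form
$\Theta=\Theta_{s_1}+\Theta_{s_2}$ is closed, positive and relatively
summable, so $m_0=f_*\Theta$ is a constant.

For $0<\delta\le1$ apply Proposition~\ref{prop.ma} on every fibre, to the
restrictions of $\omega_\delta=\delta\omega$ and $\Theta$. We get a relatively
summable function $v\ge0$ on $Y$. On the total space put
\[ T=\omega_\delta-\ddc v,\qquad \Theta'=\omega_\delta^n+\Theta.\]
On each fibre, $T$ is positive and $T^n=e^{-v}\Theta'$. In terms of a local
coordinate $t$ on $B$ there is a unique decomposition
\[ T=T_0+q\;i\,dt\wedge d\bar t,\]
where $q$ is a real function and $T_0\ge0$ has rank $n$. The form $T_0$ does
not depend on the coordinate. Define a function on $B$ by
\[ J_\delta=\frac1{n+1}\sum_{k=0}^n
f_*\big(v\,T^k\wedge\omega_\delta^{n-k}\big).\]

\begin{lemma}\label{lem.variation}
We have $0\le J_\delta\le m_0$ and
\[ \ddc J_\delta\ge f_*\big(e^{-v}\,T_0\wedge\Theta\big)
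-\delta\,f_*(\omega\wedge\Theta).\]
\end{lemma}

\begin{proof}
The bounds follow from \eqref{eq.energy}. Since $\ddc v=\omega_\delta-T$,
\[ \ddc J_\delta=\frac1{n+1}\,f_*\big(\omega_\delta^{n+1}-T^{n+1}\big).\]
The equation on the fibres gives
\[ \frac{T^{n+1}}{n+1}=q\;i\,dt\wedge d\bar t\wedge T^n
=e^{-v}(T-T_0)\wedge\Theta'.\]
By \eqref{eq.mass} the function $f_*((1-e^{-v})\Theta')$ is the constant
$m_0$. Applying $\ddc$ we get
\[ f_*\big(e^{-v}(\omega_\delta-T)\wedge\Theta'\big)
=f_*\big(e^{-v}\,i\de v\wedge\debar v\wedge\Theta'\big)\ge0.\]
These three formulas imply
\begin{equation}\label{eq.variation}
\ddc J_\delta\ge f_*\Big(\frac{\omega_\delta^{n+1}}{n+1}
+e^{-v}(T_0-\omega_\delta)\wedge(\omega_\delta^n+\Theta)\Big).
\end{equation}
The trace of $T_0$ with respect to $\omega_\delta$ is at least the trace of
its restriction to the fibre. The latter is at least $ne^{-v/n}$, because
$T^n\ge e^{-v}\omega_\delta^n$ on the fibre. Hence the terms of
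\eqref{eq.variation} which do not contain $\Theta$ add up to at least
\[ \Big(\frac{1+n\,e^{-(n+1)v/n}}{n+1}-e^{-v}\Big)\,\omega_\delta^{n+1}.\]
This is nonnegative by the inequality between arithmetic and geometric means.
It remains to use $e^{-v}\omega_\delta\wedge\Theta\le\delta\,\omega\wedge\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.propfamily}]
Choose a sequence $\delta\to0$ along which $J_\delta$ converges in the sense
of distributions. By Lemma~\ref{lem.variation} the limit is a bounded
subharmonic function. Since $B$ is an algebraic curve, the limit is constant.
Thus $\ddc J_\delta\to0$, and the lemma shows that the nonnegative forms
\begin{equation}\label{eq.vanishing}
f_*\big(e^{-v}\,T_0\wedge\Theta\big)\quad
\text{tend to $0$ in }L^1_{\rm loc}(B).
\end{equation}

Let $\theta=d\alpha$ on $Y_0$, with $\theta$ a K\"ahler form of $X_0$ and
$|\alpha|$ bounded. Transport $\alpha$ to the nearby fibres by a
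differentiable trivialization. For $t$ in a small disc $\Delta$ around $0$,
the $(1,1)$-part of $d\alpha$ on $X_t$ is still positive. So \eqref{eq.kappa}
holds on $Y_t$ with $\kappa=\omega|_{X_t}$. By Lemma~\ref{lem.poincare} and
\eqref{eq.energy},
\begin{equation}\label{eq.noncollapse}
\sup_{\delta}\int_{Y_t}v^{n+1}\omega^n<\infty\qquad(t\in\Delta).
\end{equation}

Suppose that $s_1,s_2$ are independent somewhere. Then they are independent on
a dense open subset of a component of $Y$. On this component $dt\wedge s_1$ is
not identically zero. Otherwise we would have $s_1=dt\wedge u$ there, with
$u|_{Y_t}\in H^{n-1,0}_{(2)}(Y_t)=0$. So we can choose polydiscs
$U\Subset U'\Subset Y$ over $\Delta$, having $t$ as a coordinate, such that
$s_1,s_2$ are independent and $dt\wedge s_1\ne0$ on the closure of $U'$.

Let $\xi_1,\xi_2$ span the kernels of $s_1,s_2$. Then $dt(\xi_1)\ne0$, and
\[ \xi=\xi_2-\frac{dt(\xi_2)}{dt(\xi_1)}\,\xi_1\]
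is a nowhere vanishing vector field tangent to the fibres. As $T_0\ge0$,
\[ T(\xi)=T_0(\xi)\le C\big(T_0(\xi_1)+T_0(\xi_2)\big).\]
By \eqref{eq.vanishing} the integral of $e^{-v}T(\xi)$ over $U$ tends to $0$.
After passing to a subsequence, there is $t\in\Delta$ such that
$U_t=U\cap Y_t$ is nonempty and
\[ \int_{U_t}e^{-v}\,T(\xi)\,\omega^n\longrightarrow0.\]
But on $U_t$ we have $T^n\ge e^{-v}\Theta_{s_1}\ge\lambda e^{-v}\omega^n$,
with $\lambda>0$ independent of $\delta$. In view of \eqref{eq.noncollapse},
this contradicts Lemma~\ref{lem.hadamard} with $r=1$.
\end{proof}

\bigskip
\part{Holomorphic maps and rigidity}

From now on $Z$ is a K\"ahler hyperbolic manifold of dimension $n$, with
fundamental group $G$ and universal covering $\wZ$. We fix a K\"ahler form
$\theta$ on $Z$ and a $1$-form $\alpha$ on $\wZ$ with $\theta=d\alpha$ and
$\sup|\alpha|<\infty$. We put $H=H^{n,0}_{(2)}(\wZ)$.

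\section{The Bergman map}

We need to recover $\wZ$ from $H$. The next lemma is proved by the usual
method of singular weights, and we claim no novelty for it. For related
statements see \cite{Gromov91}, \cite[Chapter 13]{Kollar} and \cite{Wang}; the
idea of producing the weights from the infinite dimensionality of spaces of
$L^2$ sections is found in \cite{Takayama}.

\begin{lemma}\label{lem.bergman}
Evaluation of forms defines a $G$-equivariant closed holomorphic embedding
$j\colon\wZ\to\Proj(H^*)$ into the space of lines of $H^*$. In particular the
canonical bundle $K_Z$ is ample.
\end{lemma}

\begin{proof}
We show first that the $1$-jets of an element of $H$ at two distinct points
$y,y'$ can be prescribed. Choose a positive Hermitian line bundle on $Z$ whose
$L^2$ holomorphic sections on $\wZ$ have no common zero. By the
$L^2$-estimates of \cite{Demailly82}, any sufficiently high power of a
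positive line bundle will do. Let $b$ be the sum of the squared pointwise
norms of an orthonormal basis of these sections. It is positive and
$G$-invariant. Let $b_k$ be the same sum for the subspace of sections
vanishing to order $k$ at $y$ and $y'$. This subspace has finite codimension,
so $b-b_k$ tends to $0$ at infinity. The zero set of $b_k$ is therefore
compact and analytic, hence finite. For $\varepsilon>0$ the bounded weight
\[ \varphi=\frac{n+1}{k}\log(b_k+\varepsilon)\]
satisfies $\ddc\varphi\ge-(C/k)\theta$, with $C$ independent of $k$ and
$\varepsilon$.

Use norms and adjoints with weight $e^{-\varphi}$, and put
$\de_\varphi=e^{\varphi}\de e^{-\varphi}$. Every compactly supported
$(n,1)$-form can be written as $a=\theta\wedge\gamma$, with $\gamma$ of type
$(n-1,0)$. We have $\|a\|=\|\gamma\|$ and
$\|\debar^*a\|=\|\de_\varphi\gamma\|$, and the Bochner--Kodaira identity gives
\[ \|\debar\gamma\|^2\le\|\debar a\|^2+\|\debar^*a\|^2+(C/k)\|a\|^2.\]
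On the other hand, $\|\gamma\|^2$ is a constant multiple of
$\int d\alpha\wedge\gamma\wedge\bar\gamma\,e^{-\varphi}$. Integrating by parts
we get $\|\gamma\|\le C(\|\debar\gamma\|+\|\de_\varphi\gamma\|)$. For a fixed
large $k$ it follows that
\[ \|a\|^2\le C\big(\|\debar a\|^2+\|\debar^*a\|^2\big),\]
uniformly in $\varepsilon$. Since $\wZ$ is complete, the $\debar$-equation for
$\debar$-closed $(n,1)$-forms can be solved with the same constant.

Let $\tau$ be a compactly supported smooth $(n,0)$-form which is holomorphic
near the zeros of $b_k$ and has the required jets. Solve
$\debar u=\debar\tau$, and pass to a weak limit as $\varepsilon\to0$. We get a
solution with $\int|u|^2\,b_k^{-(n+1)/k}<\infty$. Then $u$ is in $L^2$ and has
zero $1$-jets at $y$ and $y'$, so $\tau-u$ is the required element of $H$.

Thus $j$ is an injective immersion. The evaluation functionals $H\to\mathbb{C}$
at the points of $\wZ$ have norm bounded below, by $G$-invariance, and they
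tend weakly to $0$ at infinity. Hence $j$ is proper. The pull-back of the
Fubini--Study form is the curvature of a metric on $K_Z$, which is therefore
ample.
\end{proof}

Now let $Y\to N$ be a $G$-covering of a complex manifold and $\mathcal{E}$ a
holomorphic vector bundle on $N$. By a \emph{rank one system} we mean a
nonzero, continuous, $G$-equivariant linear map
\[ H\to H^0(Y,\mathcal{E}),\qquad \sigma\mapsto s_\sigma,\]
such that at each point the values of the $s_\sigma$ span at most a line.
Outside the common zeros of the $s_\sigma$, evaluation defines a holomorphic
map $\Phi$ with values in $\Proj(H^*)$.

\begin{lemma}\label{lem.reconstruction}
Suppose that a rank one system satisfies one of the following conditions.
\begin{enumerate}
\item $\Phi$ maps a nonempty open set into $j(\wZ)$.
\item $\dim N=n+1$ and the $s_\sigma$ are closed $n$-forms. Moreover there are
a smooth hypersurface $W\subset Y$ and a holomorphic map $g\colon W\to\wZ$, of
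rank $n$ somewhere, such that $s_\sigma|_W=g^*\sigma$ for every $\sigma$.
\end{enumerate}
Then $\Phi=j\circ\tilde h$ for a $G$-equivariant holomorphic map
$\tilde h\colon Y\to\wZ$.
\end{lemma}

\begin{proof}
Assume (2). Choose $y\in W$ and $\sigma\in H$ with $(g^*\sigma)(y)\ne0$. Near
$y$ we have $s_\tau=u_\tau s_\sigma$ for every $\tau$, and
$du_\tau\wedge s_\sigma=0$. So $\Phi$ is constant along the integral curves of
the kernel of $s_\sigma$, which are transverse to $W$. On $W$ we have
$\Phi=j\circ g$. Hence (1) holds.

Assume (1). The inverse image of the closed submanifold $j(\wZ)$ is an
analytic subset of the domain of $\Phi$. It is $G$-invariant and has nonempty
interior, and $G$ permutes the components of $Y$ transitively. So it is the
whole domain. Dividing locally by an equation of the common divisor of the
$s_\sigma$, we extend $\Phi$ outside an analytic set of codimension at least
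two. Then $j^{-1}\circ\Phi$ descends to a holomorphic map
$h\colon N\setminus\Sigma\to Z$, where $\Sigma$ has codimension at least two.
Since $Z$ is projective, $h$ is meromorphic on $N$. Since $N$ is smooth and
$Z$ has no rational curves, $h$ is holomorphic on $N$. The $G$-coverings $Y$
and $h^*\wZ$ are isomorphic over $N\setminus\Sigma$, and the isomorphism
extends over $N$.
\end{proof}

\section{The extension theorems}

\begin{theorem}\label{thm.subvariety}
Let $M$ be a projective manifold, $X\subseteq M$ a closed subvariety, and
$g\colon M\to Z$ a continuous map whose restriction to $X$ is a surjective
morphism. Then there is a morphism $h\colon M\to Z$ which agrees with $g$ on
$X$ and induces the same homomorphism of fundamental groups as $g$.
\end{theorem}

\begin{proof}
We may assume $X\ne M$. Let $Y=g^*\wZ$, with its natural map
$\tilde g\colon Y\to\wZ$. A surjective morphism of projective manifolds
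induces a homomorphism of fundamental groups with image of finite index, so
all the coverings below have finitely many components. For $\sigma\in H$ let
$s_\sigma$ be the $(n,0)$-component of the class
$\tilde g^*\sigma\in H^n_{(2)}(Y)$. It is a closed $L^2$ holomorphic $n$-form.
If $\nu\colon X'\to M$ is a morphism from a projective manifold with image in
$X$, then $g\circ\nu$ is holomorphic. Since $\nu^*$ preserves the Hodge
decomposition,
\begin{equation}\label{eq.restriction}
\nu^*s_\sigma=(\tilde g\circ\nu)^*\sigma\qquad\text{as forms on }\nu^*Y.
\end{equation}

Let $N=\Grass(n,T_M)$ be the bundle of tangent $n$-planes. Restriction to
planes turns the $s_\sigma$ into sections of a line bundle on the
$G$-covering $\Grass(n,T_Y)$ of $N$. By \eqref{eq.restriction} they are not
all zero, so they form a rank one system. We claim that its map $\Phi$ sends
$(y,P)$ into $j(\wZ)$ whenever it is defined at $(y,P)$ and $y$ lies over a
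point $x\notin X$.

Choose a subvariety $X_1\subseteq X$ of dimension $n$ with $g(X_1)=Z$. There
is a subvariety $M_1\subseteq M$ of dimension $n+1$ which contains $X_1$ and
$x$, is smooth at $x$, and satisfies $P\subset T_xM_1$. Indeed, by Bertini's
theorem we can take the intersection of $\dim M-n-1$ general hypersurfaces of
large degree containing $X_1$ and tangent at $x$ to a fixed $(n+1)$-plane
through $P$. Take a projective resolution $M_2\to M_1$, which is an
isomorphism over $x$, such that a smooth hypersurface $D\subset M_2$ maps onto
$X_1$.

The morphism $D\to Z$ is generically finite. The pull-backs of $\theta$ and
$\alpha$ therefore satisfy the hypotheses of Theorem~\ref{thm.propcompact}.
So the pull-backs of the $s_\sigma$ to the induced covering of $M_2$ form a
rank one system of closed $n$-forms. By \eqref{eq.restriction} it satisfies
condition (2) of Lemma~\ref{lem.reconstruction}, and its map takes values in
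$j(\wZ)$. The value of this map at $y$ is $\Phi(y,P)$, which proves the claim.

Lemma~\ref{lem.reconstruction} now gives an equivariant holomorphic map
$\Grass(n,T_Y)\to\wZ$. It is constant on the compact fibres over $Y$, so it
factors through $\tilde h\colon Y\to\wZ$. Let $y$ lie over a general point of
$X$, and let $P$ be a plane tangent to $X$ on which $dg$ is injective. By
\eqref{eq.restriction}, applied to a resolution of $X$, we have
$\Phi(y,P)=j(\tilde g(y))$. Hence $\tilde h=\tilde g$ over $X$. The map
$\tilde h$ descends to the required $h$, and its equivariance gives the
statement on fundamental groups.
\end{proof}

\begin{corollary}
If $Z$ is a complex submanifold of a projective manifold $M$ and is a
topological retract of $M$, then it is a holomorphic retract. If $Z$ is
aspherical, it is enough that $\pi_1(Z)\to\pi_1(M)$ have a left inverse.
\end{corollary}

\begin{corollary}
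Assume that $Z$ is aspherical. Let $X$ be a smooth ample divisor in a
projective manifold $M$ of dimension at least three. Then every surjective
morphism $X\to Z$ extends to $M$.
\end{corollary}

\begin{proof}[Proof of the corollaries]
If $Z$ is aspherical, a map $X\to Z$ extends continuously to $M$ as soon as
its homomorphism of fundamental groups factors through $\pi_1(M)$. For an
ample divisor this holds by the Lefschetz theorem. Now apply
Theorem~\ref{thm.subvariety}.
\end{proof}

\begin{theorem}\label{thm.family}
Let $f\colon\sX\to B$ be a smooth projective morphism with connected fibres
over a quasi-projective manifold. Let $g\colon\sX\to Z$ be a continuous map
whose restriction to one fibre $X_0$ is a finite surjective morphism. Then
there is a holomorphic map $h\colon\sX\to Z$ which agrees with $g$ on $X_0$
and induces the same homomorphism of fundamental groups as $g$.
\end{theorem}

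\begin{proof}
Let $Y=g^*\wZ$ and $g_0=g|_{X_0}$. Since $g_0$ is finite, $g_0^*\theta$ has
positive volume on every subvariety of the projective manifold $X_0$. By
\cite{DP} there is a K\"ahler form $g_0^*\theta+\ddc u$ on $X_0$. It has a
bounded primitive on $Y_0$, so $Y_0\to X_0$ is hyperbolic and every $Y_t$
satisfies \eqref{eq.gap}.

For $\sigma\in H$ the classes $\tilde g^*\sigma|_{Y_t}$ form a global flat
section of $H^n_{(2)}(Y_t)$, which has type $(n,0)$ at $0$. Every point of $B$
is joined to $0$ by the image of a smooth algebraic curve. By
Theorem~\ref{thm.fixed} the section has type $(n,0)$ everywhere. It therefore
defines a smooth section $e_\sigma$ of the relative canonical bundle of $Y$
over $B$. By Proposition~\ref{prop.closed}, $e_\sigma$ is holomorphic over
every disc in $B$, and so it is holomorphic. The $e_\sigma$ form a rank one
system, whose map $\Phi$ equals $j\circ\tilde g$ on $Y_0$.

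Pull the family back to a smooth algebraic curve passing through $0$ and a
given point of $B$. By Proposition~\ref{prop.closed} the $e_\sigma$ lift to
closed holomorphic $n$-forms $s_\sigma$, equivariantly because the lift is
unique. By Theorem~\ref{thm.propfamily} these form a rank one system. It
satisfies condition (2) of Lemma~\ref{lem.reconstruction}, with $W=Y_0$. Thus
$\Phi$ takes values in $j(\wZ)$ over this curve, and hence wherever it is
defined. A second application of Lemma~\ref{lem.reconstruction} gives $h$.
\end{proof}

\section{Monodromy and rigidity}

Let $\mathcal{H}(Z)$ be the group of homotopy classes of homotopy equivalences
$Z\to Z$. If $Z$ is aspherical, then $\mathcal{H}(Z)=\Out(G)$.

\begin{theorem}\label{thm.isotrivial}
Let $\sX\to B$ be a smooth projective family over a quasi-projective manifold,
with $X_0=Z$. If the monodromy $\pi_1(B,0)\to\mathcal{H}(Z)$ has finite image,
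then every fibre is isomorphic to $Z$.
\end{theorem}

\begin{proof}
Fix $t\in B$. Pull the family back to a smooth affine curve through $0$ and
$t$, and then to a finite \'etale covering of this curve. We may thus assume
that $B$ is an affine curve and that the monodromy is trivial. Then $B$
deformation retracts to a bouquet of circles at $0$, and $\sX$ retracts to a
union of mapping tori glued along $X_0$. Each is the mapping torus of a
diffeomorphism homotopic to the identity, so it retracts to $X_0$.

Hence there is a continuous retraction $\sX\to Z$, and by
Theorem~\ref{thm.family} a holomorphic one, say $h$. The morphism
$h|_{X_t}\colon X_t\to Z$ is homotopic to an orientation preserving
diffeomorphism. It contracts no curve, because curves are nonzero in homology.
So it is finite of degree one, and it is an isomorphism.
\end{proof}

\begin{corollary}\label{cor.rigid}
Assume that the diffeomorphisms of $Z$ form finitely many homotopy classes.
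This holds, for instance, if $Z$ is aspherical and $\Out(\pi_1(Z))$ is finite.
Then every small deformation of $Z$ is isomorphic to $Z$, and $Z$ can be
defined over a number field.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem.bergman} we can embed $Z$ by a high power of $K_Z$ with
vanishing higher cohomology. The embedding extends to every small deformation.
So each small deformation is a fibre over an irreducible component, passing
through $[Z]$, of the open subscheme of the Hilbert scheme which parametrizes
smooth subvarieties. Apply Theorem~\ref{thm.isotrivial} to resolutions of
these components: all their fibres are isomorphic to $Z$. The components are
defined over $\overline{\mathbb{Q}}$, so they have
$\overline{\mathbb{Q}}$-points.
\end{proof}

\begin{remark}
An aspherical compact K\"ahler manifold of dimension at least two with word
hyperbolic fundamental group is K\"ahler hyperbolic \cite[0.3.A]{Gromov91},
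and its fundamental group has finite $\Out$ \cite[5.4.A]{Gromov87}. So
Corollary~\ref{cor.rigid} applies, in particular, to the negatively curved
manifolds of Yau's conjecture. Theorem~\ref{thm.isotrivial} also applies to
manifolds which have moduli or are not aspherical, such as smooth ample
divisors in products of curves of genus at least two.
\end{remark}

\begin{example}\label{ex.sharp}
Theorem~\ref{thm.isotrivial} fails for arbitrary manifolds of general type.
Let $S$ be a simply connected surface with ample canonical bundle, and blow up
the diagonal of $S\times S$. The resulting family over $S$ has trivial
monodromy, but it is not isotrivial because $S$ has finitely many
automorphisms. The base must be algebraic, as is shown by any nontrivial
deformation of a curve of genus at least two over a disc. Finally, the map
$X\to Z$ in Theorem~\ref{thm.subvariety} must be surjective: take for $X$ a
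point and for $g$ a homeomorphism between nonisomorphic curves of genus two.
\end{example}

\end{document}
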